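\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{How to build a saturated category that is not smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\def\Q{\mathbb Q}
\def\lra{\longrightarrow}
\def\Hom{\mathrm{Hom}}
\def\RHom{\mathrm{RHom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Perf{\mathrm{Perf}}
\def\Loc{\mathrm{Loc}}
\def\thick{\mathrm{thick}}
\def\tr{\mathrm{tr}}
\def\at{\mathrm{at}}
\def\mc{\mathcal}
\def\mf{\mathfrak}
\def\cO{\mathcal O}
\newcommand{\heading}[1]{\vspace{0.2in}\noindent{\bf #1}\par\nopagebreak
\vspace{0.05in}\noindent\ignorespaces}

\begin{document}

\maketitle
\baselineskip 14pt

\begin{abstract}
Over any field of characteristic zero we construct a proper differential graded
algebra whose category of perfect modules is saturated, in the sense of Bondal and
Kapranov, but has no strong generator. In particular, a saturated dg algebra need
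not be smooth.
\end{abstract}


\heading{Saturated categories, strong generators and smoothness}
A triangulated category $\mc{T}$ over a field $\Bbbk$ is \emph{Ext-finite} if
$\bigoplus_n \Hom(X,X'[n])$ is finite-dimensional for all objects $X,X'$.
A cohomological functor $H$ from $\mc{T}$ or $\mc{T}^{op}$ to vector spaces has
\emph{finite type} if $\bigoplus_n H(X[n])$ is finite-dimensional for every $X$
(all our functors are $\Bbbk$-linear). Bondal and Kapranov~\cite{BK} call an
Ext-finite category \emph{saturated} if all such functors, of either variance, are
representable. The basic example is the bounded derived category $D^b(Y)$ of
coherent sheaves on a smooth projective variety $Y$, see \cite{BK} and
\cite[Theorem 1.1]{BV}.

For an object $X$ let $\langle X\rangle_1$ consist of the direct summands of finite
direct sums of shifts of $X$. Let $\langle X\rangle_{n+1}$ consist of the direct
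summands of cones of maps from objects of $\langle X\rangle_1$ to objects of
$\langle X\rangle_n$. The union $\thick(X)$ of these is the smallest thick
subcategory containing $X$. One calls $X$ a \emph{strong generator} if
$\mc{T}=\langle X\rangle_n$ for some $n$.

Given a dg $\Bbbk$-algebra $A$, we write $D(A)$ for the derived category of right dg
modules and $\Perf(A)=\thick(A)$ for the subcategory of perfect ones. The algebra is
\emph{proper} if its total cohomology $H(A)$ is finite-dimensional, and
\emph{smooth} if it is perfect as a bimodule over itself. For proper $A$ there are
implications
\begin{equation} \label{eq-impl}
\begin{array}{ccl}
A \mbox{ is smooth} & \Longrightarrow & \Perf(A) \mbox{ has a strong generator} \\
 & \Longrightarrow & \Perf(A) \mbox{ is saturated.}
\end{array}
\end{equation}
The first is \cite[Lemmas 3.5, 3.6]{Lu}. The second is the representability theorem
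of Bondal and Van den Bergh~\cite[Theorem 1.3]{BV}.

Each of the three conditions has served as a definition of a nonsingular proper
noncommutative space~\cite{BK, O1, TV}, and in \cite{TV} the word ``saturated'' is
used for the first one. They agree whenever $\Perf(A)$ has a dg embedding into some
$D^b(Y)$, because a saturated subcategory is admissible. Over a perfect field this
covers finite-dimensional dg algebras, by a theorem of Orlov~\cite{O2}, and proper dg
algebras with no cohomology in positive degrees, by a theorem of Raedschelders and
Stevenson~\cite{RS}. Over an imperfect field a finite inseparable extension of
$\Bbbk$ separates the first condition from the second.

To our knowledge, it has remained open whether a saturated proper dg algebra over a
perfect field must be smooth, or must at least have a strong generator. We will show
that both answers are negative. We start by restating the last condition in
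(\ref{eq-impl}) in terms of modules.

\begin{lemma} \label{lemma-crit}
Let $A$ be a proper dg algebra. All contravariant cohomological functors of finite
type on $\Perf(A)$ are representable if and only if all right dg $A$-modules with
finite-dimensional cohomology are perfect.
\end{lemma}

\noindent
\emph{Proof:} Assume that the functors are representable and that $H(N)$ is
finite-dimensional. Then $\Hom(-,N)$ has finite type on $\Perf(A)$, so it is
represented by a perfect module $X$. The identity of $X$ corresponds to a map $X\to N$
which is bijective on $\Hom(A[n],-)$ for all $n$. Hence $X\cong N$.

Conversely, on the compact objects of a compactly generated category any
contravariant cohomological functor with finite-dimensional values is the restriction
of $\Hom(-,N)$ for some object $N$ of the whole category, see
\cite[Lemma 2.14]{CKN}. If the functor has finite type, $H(N)$ is finite-dimensional,
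and $N$ is perfect by assumption. $\square$

\vspace{0.06in}

Since $\Perf(A)^{op}\cong \Perf(A^{op})$, covariant functors correspond in the same
way to left modules.

Our dg algebras will be endomorphism algebras of complexes. For an ordinary
$\Bbbk$-algebra $R$, modules are left modules and $D(R)$ is their derived category.
Let $K$ be a bounded complex of finitely generated projective $R$-modules. Denote by
$\Loc(K)$ the smallest triangulated subcategory of $D(R)$ that contains $K$ and is
closed under direct sums. By Keller's theorem~\cite{Ke}, the functor $\Hom_R(K,-)$
gives equivalences
\begin{equation} \label{eq-keller}
\Loc(K)\cong D(\End_R(K)), \quad\quad \thick(K)\cong \Perf(\End_R(K)).
\end{equation}


\heading{Odd generators with a prescribed differential}
By Lemma~\ref{lemma-crit}, we need a ring with very few modules. For comparison, Khovanov's
categorification of the positive half of quantum $\mf{gl}(1|2)$ removes unwanted
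modules by means of generators of degree $-1$, see~\cite{Kh}. In the
Lipshitz--Ozsv\'ath--Thurston rings~\cite{LOT} that he uses, a crossing $\sigma$
satisfies $\sigma^2=0$ and $d\sigma=1$, so that all modules become contractible. In
the weights with two odd strands he finds an odd generator whose differential is a
product of dots. There the ring becomes acyclic once this product is inverted, and
only the hypersurface on which it vanishes survives.

We will adjoin an odd generator whose differential is a deformation parameter
$s$. This can be done even if the differential
squares to a nonzero multiple of $s$ before the generator is adjoined.

Let $R$ be a $\Bbbk$-algebra with a central non-zero-divisor $s$. Assume that $R$ is
$s$-adically complete, and let $\Lambda=R/sR$. Let $P$ be a bounded complex of
finitely generated projective $\Lambda$-modules. Idempotent matrices lift from
$\Lambda$ to $R$, so $P$ lifts to a finitely generated graded projective $R$-module
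$\widetilde{P}$. The differential lifts to an $R$-linear map $\delta$ of degree one.
Then
$$ \delta^2 = sc $$
for a unique $R$-linear map $c$ of degree two, and $c$ commutes with $\delta$.
Adjoin a symbol $\sigma$ of degree $-1$ with $\sigma^2=0$, and put
\begin{equation} \label{eq-K}
K=\widetilde{P}\oplus \sigma\widetilde{P}, \quad\quad
d(p)=\delta p-\sigma cp, \quad\quad d(\sigma p)=sp-\sigma\delta p .
\end{equation}

\begin{lemma} \label{lemma-odd}
\begin{enumerate}
\item[(a)] $K$ is a complex, and multiplication by $\sigma$ satisfies $d\sigma=s$
in the dg algebra $\End_R(K)$.
\item[(b)] The map $K\to P$ taking $p+\sigma p'$ to $p$ modulo $s$ is a
quasi-isomorphism.
\item[(c)] If $\thick(K)$ has a strong generator, then a single power of $s$
annihilates the cohomology of all objects of $\thick(K)$.
\end{enumerate}
\end{lemma}

\noindent
\emph{Proof:} (a) We compute
$$ d^2(p)=(\delta^2-sc)p+\sigma(\delta c-c\delta)p=0, \quad\quad
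d^2(\sigma p)=\sigma(\delta^2-sc)p=0 .$$
The identity $d\circ\sigma+\sigma\circ d=s$ is read off from (\ref{eq-K}).

(b) This is a surjective chain map with kernel
$s\widetilde{P}\oplus\sigma\widetilde{P}$. On the kernel we can divide $\sigma$ by
$s$, getting the operator $sp+\sigma p'\mapsto \sigma p$. Its differential is $1$, so
the kernel is contractible.

(c) Multiplication by $s$ is an endomorphism of the identity functor of $D(R)$, and
it vanishes on $K$ by (a). Suppose that $X'\to X\to X''$ is a distinguished triangle,
with $s^a=0$ on $X'$ and $s^b=0$ on $X''$. Then $s^b:X\to X$ factors through $X'$, so
$s^{a+b}=0$ on $X$. Hence each $X\in\thick(K)$ is killed by some power $s^m$, and all
of $\langle X\rangle_n$ is then killed by $s^{mn}$. $\square$

\vspace{0.06in}

\emph{Remark:} The map $c$ is Eisenbud's operator~\cite{Ei}. That the torsion objects
of a formal deformation have a compact generator, even when the original generator
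does not lift, was used by Lowen and Van den Bergh~\cite{LV}.

\vspace{0.06in}

We now look for a deformation in which no nonzero coherent sheaf lifts, although
there are torsion sheaves on which arbitrarily high powers of $s$ act nontrivially.


\heading{Sheaves on an abelian surface as modules over a ring}
Until further notice $\Bbbk$ has characteristic zero and contains $\sqrt{2}$ and
$\sqrt{3}$. Let $E$ be an elliptic curve over $\Bbbk$ with two distinct rational
points $p_0,p_1$, for instance $y^2=x^3-x$. Consider the affine open subsets
$$ U_0=E\setminus\{p_0\}, \quad\quad U_1=E\setminus\{p_1\}, \quad\quad
U_{01}=U_0\cap U_1 .$$
We view the indices $0,1,01$ as the cells of an interval. The products of these
subsets are nine affine open subsets $U_\alpha$ of the abelian surface
$$ Y=E\times E, $$
indexed by the cells $\alpha$ of a square. They cover $Y$, and the family is closed
under intersections. Write $\alpha\le\beta$ if $\alpha$ is a face of $\beta$. In this
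case $U_\beta\subset U_\alpha$.

Following Gerstenhaber and Schack~\cite{GS}, we assemble the coordinate rings into
one algebra
$$ \Lambda=\bigoplus_{\alpha\le\beta}\cO(U_\beta)\,e_{\beta\alpha}, \quad\quad
(a\,e_{\gamma\beta})(b\,e_{\beta\alpha})=(a\cdot b|_{U_\gamma})\,e_{\gamma\alpha}, $$
all other products being zero. The unit is the sum of the idempotents
$e_\alpha=e_{\alpha\alpha}$. We have $\Lambda=\Lambda_E\otimes\Lambda_E$, where
$\Lambda_E$ is defined in the same way from $U_0,U_1,U_{01}$.

A $\Lambda$-module $M$ consists of $\cO(U_\alpha)$-modules $M_\alpha=e_\alpha M$ and
compatible restriction maps $M_\alpha\to M_\beta$ for $\alpha\le\beta$. A
quasi-coherent sheaf $F$ on $Y$ gives the module
$\Gamma F=\bigoplus_\alpha F(U_\alpha)$. The functor $\Gamma$ is exact. By gluing of
sheaves, it identifies quasi-coherent sheaves with the modules for which all maps
\begin{equation} \label{eq-cart}
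\cO(U_\beta)\otimes_{\cO(U_\alpha)}M_\alpha\lra M_\beta
\end{equation}
are bijective. We call a module \emph{coherent} if it is isomorphic to $\Gamma F$ with
$F$ coherent.

\begin{lemma} \label{lemma-gamma}
The functor $\Gamma:D^b(Y)\to D(\Lambda)$ is fully faithful. Its essential image
consists of the complexes with bounded coherent cohomology, and these complexes are
perfect.
\end{lemma}

\noindent
\emph{Proof:} Let $j_\alpha:U_\alpha\to Y$ be the inclusion, and regard $M_\alpha$ as
a sheaf on $U_\alpha$. The restriction maps, taken with the cellular signs, define a
complex of quasi-coherent sheaves $C(M)$ with
$C^n(M)=\bigoplus_{\dim\alpha=n}j_{\alpha*}M_\alpha$. The functor $C$ is exact, since
the maps $j_\alpha$ are affine. The functor $H^0C$ is right adjoint to $\Gamma$.

Any $M$ embeds into $\bigoplus_\beta M^{(\beta)}$, where $M^{(\beta)}$ has $M_\beta$ at
each face of $\beta$ and zero elsewhere. The complex $C(M^{(\beta)})$ is the tensor
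product of $j_{\beta*}M_\beta$ with the cochain complex of a closed cell, so it has no
higher cohomology. Therefore $C$ computes the derived functor of $H^0C$. On the other
hand, $C(\Gamma F)$ is a resolution of $F$, by the Mayer--Vietoris sequence in each of
the two factors of $Y$. So the unit of the derived adjunction is invertible, and
$\Gamma$ is fully faithful. Its image is then the triangulated subcategory generated by
the coherent modules.

Finally, we show that $M$ is perfect if every $M_\alpha$ is finitely generated. After
filtering we may assume that $M$ is concentrated at one cell $\alpha$. The ring
$\cO(U_\alpha)$ is regular and $\Lambda e_\alpha$ is flat over it, so
$\Lambda e_\alpha\otimes_{\cO(U_\alpha)}M_\alpha$ is perfect. It maps onto $M$. The
kernel has finitely generated components and is concentrated at cells of larger
dimension, and we conclude by descending induction on $\dim\alpha$. $\square$


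\heading{Two derivations and a deformation}
Let $\xi$ be a nonzero global vector field on $E$, and $\omega$ the $1$-form with
$\omega(\xi)=1$. Let $\eta\in H^1(E,\cO)$ be the element for which
$\eta\,\omega\in H^1(E,\Omega^1)$ is the class of a rational point. Represent $\eta$ by
a \v{C}ech cocycle $f\in\cO(U_{01})$. For cells $\alpha\le\beta$ of the interval put
$f_{\beta\alpha}=f$ if $(\beta,\alpha)=(01,1)$, and $f_{\beta\alpha}=0$ otherwise.
Since $f_{\gamma\alpha}=f_{\gamma\beta}+f_{\beta\alpha}$, the formula
$$ \theta^{\lambda}(a\,e_{\beta\alpha})=
(\xi(a)+\lambda f_{\beta\alpha}a)\,e_{\beta\alpha} $$
defines a derivation of $\Lambda_E$ for each $\lambda\in\Bbbk$. We get two commuting
derivations of $\Lambda$,
$$ \theta_1=\theta^{\lambda_1}\otimes 1, \quad \theta_2=1\otimes\theta^{\lambda_2},
\quad\quad \lambda_1=\sqrt{2},\quad \lambda_2=\sqrt{3}. $$
We write $\xi_k,\omega_k,\eta_k$ for the copies of $\xi,\omega,\eta$ on the $k$-th
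factor of $Y$.

From now on $R$ is the space $\Lambda[[s]]$ with the $\Bbbk[[s]]$-bilinear product
\begin{equation} \label{eq-star}
a*b=\sum_{n\ge 0}\frac{s^n}{n!}\,\theta_1^n(a)\,\theta_2^n(b).
\end{equation}
This is Gerstenhaber's deformation along a pair of commuting derivations~\cite{Ge}.
It is associative, since both ways of multiplying $a,b,c$ give
$$ \sum_{j,k,l\ge 0}\frac{s^{j+k+l}}{j!\,k!\,l!}\,
\theta_1^{j+k}(a)\ \theta_2^{j}\theta_1^{l}(b)\ \theta_2^{k+l}(c). $$
The ring $R$ is complete, $s$ is a central non-zero-divisor, and $R/sR=\Lambda$. The
$e_\alpha$ are killed by both derivations and remain orthogonal idempotents. Put
$R_\alpha=e_\alpha Re_\alpha$.

Call an $R$-module $N$ \emph{cartesian} if each of its elements is killed by a power
of $s$ and the multiplication maps
$$ e_\beta Re_\alpha\otimes_{R_\alpha}e_\alpha N\lra e_\beta N, \quad\quad
\alpha\le\beta, $$
are bijective. If $sN=0$, these are the maps (\ref{eq-cart}). Thus the cartesian
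modules killed by $s$ are the quasi-coherent sheaves on $Y$.

\begin{lemma} \label{lemma-cart}
Cartesian modules are closed under kernels, images, cokernels, extensions and direct
sums.
\end{lemma}

\noindent
\emph{Proof:} Let $L=e_\beta Re_\alpha$. By the five lemma, it is enough to show that
$L\otimes_{R_\alpha}-$ is exact on $s$-power torsion modules. Neither $L$ nor
$R_\alpha$ has $s$-torsion. So for a module $M$ killed by $s$ we have
$$ \mathrm{Tor}_n^{R_\alpha}(L,M)=
\mathrm{Tor}_n^{\cO(U_\alpha)}(\cO(U_\beta),M)=0, \quad\quad n>0. $$
This vanishing passes to extensions and direct limits, hence to all $s$-power torsion
modules. $\square$


\heading{Adjoining the odd generator}
Choose $G\in D^b(Y)$ with $\thick(G)=D^b(Y)$; such an object exists by
\cite[Theorem 3.1.1]{BV}. By Lemma~\ref{lemma-gamma}, $\Gamma G$ is quasi-isomorphic
to a bounded complex $P$ of finitely generated projective $\Lambda$-modules, and
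$\Gamma$ identifies $D^b(Y)$ with $\thick(P)$. Form the complex $K$ of $R$-modules as
in (\ref{eq-K}), and let
$$ A=\End_R(K). $$

\begin{theorem} \label{thm-main}
The dg algebra $A$ is proper, and every left or right dg $A$-module with
finite-dimensional cohomology is perfect, but $\Perf(A)$ has no strong generator.
Consequently, $\Perf(A)$ is saturated and $A$ is not smooth.
\end{theorem}

The second sentence follows from the first by Lemma~\ref{lemma-crit} and
(\ref{eq-impl}). The properties in the first sentence are unchanged if we view $A$ as
an algebra over a subfield of finite index. So the theorem gives an example over any
field of characteristic zero: construct $A$ after adjoining $\sqrt{2}$ and $\sqrt{3}$,
and restrict scalars.

\vspace{0.06in}

We begin the proof with properness. The restriction functor $D(\Lambda)\to D(R)$
takes $P$ to $K$, by Lemma~\ref{lemma-odd}(b). Its left and right adjoints are
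$$ i^*=\Lambda\otimes^{\mathbf{L}}_R-, \quad\quad i^!=\RHom_R(\Lambda,-). $$
The $R$-module $\Lambda$ has the free resolution $s:R\to R$. Hence
$i^!\cong i^*[-1]$, and $i^!$ commutes with direct sums. The resolution also gives
exact sequences of $\Lambda$-modules
\begin{equation} \label{eq-ses}
0\lra H^{n-1}(N)/sH^{n-1}(N)\lra H^n(i^!N)\lra H^n(N)[s]\lra 0
\end{equation}
for $N\in D(R)$. Here and below $H[s^m]$ denotes the kernel of $s^m$ on a module $H$.

\begin{lemma} \label{lemma-proper}
\begin{enumerate}
\item[(a)] All coherent $\Lambda$-modules belong to $\thick(K)$, and all objects of
$\Loc(K)$ have cartesian cohomology.
\item[(b)] The functor $i^!$ takes $\thick(K)$ to $\thick(P)$ and $\Loc(K)$ to
$\Loc(P)$.
\item[(c)] $A$ is proper. Its graded linear dual $A^*$ is quasi-isomorphic to $A[3]$
as a left dg module, and also as a right dg module.
\end{enumerate}
\end{lemma}

\noindent
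\emph{Proof:} (a) Coherent modules lie in $\thick(P)$, which restricts into
$\thick(K)$. The second claim follows from Lemma~\ref{lemma-cart}, since the
cohomology of $K$ is coherent.

(b) By (\ref{eq-ses}), the complex $i^!K$ has bounded coherent cohomology, so it lies
in $\thick(P)$. Both claims follow.

(c) The total cohomology of $A$ is
$\bigoplus_n\Hom(K,K[n])=\bigoplus_n\Hom(P,i^!K[n])$. It is finite-dimensional by
(b). The canonical bundle of $Y$ is trivial, so Serre duality gives isomorphisms,
natural in $Z\in\thick(K)$,
\begin{eqnarray*}
\Hom(Z,K)^* & \cong & \Hom(i^*Z,P)^* \ \cong\ \Hom(P,i^*Z[2]) \\
 & \cong & \Hom(P,i^!Z[3]) \ \cong\ \Hom(K,Z[3]).
\end{eqnarray*}
Let $Z$ run over the shifts of $K$. We find that $H(A)^*$ is freely generated, as an
$H(A)$-module on one side, by a linear form $t$ on $H^3(A)$. This means that the pairing
$t(ab)$ on the finite-dimensional algebra $H(A)$ is nondegenerate, so $t$ is a free
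generator on the other side too. Acting on a cocycle that represents $t$ gives the two
quasi-isomorphisms. $\square$


\heading{Comparison with the Chern character}
We next show that no nonzero coherent sheaf on $Y$ survives the deformation, even to
first order. Computing an obstruction from the Atiyah class and taking its trace is a
standard method, see Buchweitz and Flenner~\cite{BF} and Toda~\cite{To}. In Toda's
terms, our deformation has a gerbe component, a commutative component and a Poisson
component. These obstruct, respectively, sheaves of positive rank, sheaves on curves
and sheaves on points. The numbers $\lambda_1,\lambda_2$ were chosen so that the
contributions cannot cancel.

\begin{lemma} \label{lemma-nolift}
Let $N$ be an $R$-module such that $N[s]=sN$, and assume that this $\Lambda$-module is
coherent. Then $N=0$.
\end{lemma}

\noindent
\emph{Proof:} Multiplication by $s$ identifies $M=N/sN$ with $sN$, so $M=\Gamma F$
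for a coherent sheaf $F$. Choose a splitting $N=M\oplus sM$ of vector spaces. An element
$a\in\Lambda\subset R$ then acts as $a+s\varphi(a)$, with
$\varphi(a)\in\End_\Bbbk(M)$. By (\ref{eq-star}),
\begin{equation} \label{eq-cob}
a\varphi(b)-\varphi(ab)+\varphi(a)b=\theta_1(a)\theta_2(b)
\quad \mbox{ in } \End_\Bbbk(M).
\end{equation}
The Hochschild cohomology ring of $\Lambda$ with coefficients in $\End_\Bbbk(M)$ is
$\Ext^*_\Lambda(M,M)$, which equals $\Ext^*_Y(F,F)$ by Lemma~\ref{lemma-gamma}. Let
$t_k\in\Ext^1_Y(F,F)$ be the class of $\theta_k$. Equation (\ref{eq-cob}) says that
$$ t_1t_2=0 . $$

Let us identify $t_k$. The class of a derivation $\theta$ of $\Lambda$ depends linearly
on $\theta$. It is represented by the self-extension $M\oplus M$ with the action
$$ a\cdot(m,m')=(am,\ \theta(a)m+am'). $$
The derivation $\theta_k$ is a sum of two terms. For the term $\xi_k$, we get the
pushout along $\xi_k$ of the first jet extension of $F$ by $\Omega^1_Y\otimes F$. The
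class of the jet extension is the Atiyah class of $F$, which we write as
$$ \at(F)=u_1\omega_1+u_2\omega_2, \quad\quad u_k\in\Ext^1_Y(F,F). $$
For the other term, the extension is split over each $U_\alpha$, and its restriction
maps are twisted by the cocycle $\lambda_kf$ from the $k$-th factor. Therefore
$$ t_k=\pm u_k\pm\lambda_k\eta_k\cdot\mathrm{id}_F . $$
The signs will play no role.

We use the standard properties of the trace $\tr:\Ext^*_Y(F,F)\to H^*(Y,\cO)$, see
\cite[Section 10.1]{HL}. It is linear over $H^*(Y,\cO)$, which is the exterior algebra
on $\eta_1,\eta_2$. It vanishes on graded commutators and takes $\mathrm{id}_F$ to the
rank $r$ of $F$. Up to sign, $\tr(\at(F))$ and $\frac12\tr(\at(F)^2)$ are the classes
$c_1(F)$ and $\mathrm{ch}_2(F)$ in Hodge cohomology.

Let $d_1,d_2$ be the degrees of $c_1(F)$ on $E\times\{p_0\}$ and $\{p_0\}\times E$. By
Riemann--Roch, the degree of $\mathrm{ch}_2(F)$ is the Euler characteristic
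$\chi=\chi(F)$. Our normalization of $\eta$ gives
\begin{eqnarray*}
\tr(u_1) & \in & \pm d_1\eta_1+\Bbbk\eta_2, \\
\tr(u_2) & \in & \pm d_2\eta_2+\Bbbk\eta_1, \\
\tr(u_1u_2) & = & \pm\chi\,\eta_1\eta_2 .
\end{eqnarray*}
Consequently,
$$ 0=\tr(t_1t_2)=
\left(\pm\chi\pm\sqrt{2}\,d_2\pm\sqrt{3}\,d_1\pm\sqrt{6}\,r\right)\eta_1\eta_2 . $$
The numbers $1,\sqrt{2},\sqrt{3},\sqrt{6}$ are linearly independent over $\Q$, so the
integers $\chi,d_1,d_2,r$ are all zero. The Hilbert polynomial of $F$ for the ample
line bundle $\cO(p_0)\boxtimes\cO(p_0)$ is $rn^2+(d_1+d_2)n+\chi$. Since it vanishes,
$F=0$ and $N=0$. $\square$

\begin{lemma} \label{lemma-bounded}
Let $H$ be a cartesian $R$-module such that $H[s]$ and $H/sH$ are coherent. Then $H$
has a finite filtration with coherent quotients.
\end{lemma}

\noindent
\emph{Proof:} All modules in this proof are cartesian, by Lemma~\ref{lemma-cart}. The
images of the submodules $H[s^m]$ in $H/sH$ form an exhaustive increasing chain of
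subsheaves of a coherent sheaf. Hence $H=H[s^m]+sH$ for some $m$. The module $H'=s^mH$
then satisfies $sH'=H'$.

Let $N=H'[s^2]$. Since $s$ is surjective on $H'$, we have $sN=H'[s]=N[s]$. This module
is a subsheaf of $H[s]$, so it is coherent. Lemma~\ref{lemma-nolift} gives $N=0$. Every
element of $H'$ is killed by a power of $s$, so $H'=0$ as well.

Thus $H=H[s^m]$. Multiplication by $s^j$ embeds $H[s^{j+1}]/H[s^j]$ into $H[s]$, so
these quotients are coherent. $\square$


\heading{Modules with finite-dimensional cohomology}
We can now prove that such dg $A$-modules are perfect.

\vspace{0.06in}

{\it Case of right modules.} In view of (\ref{eq-keller}), we are given
$N\in\Loc(K)$ with $\bigoplus_n\Hom(K,N[n])$ finite-dimensional, and we must show that
$N\in\thick(K)$.

By Lemma~\ref{lemma-proper}(b), the complex $i^!N$ belongs to $\Loc(P)$. By adjunction,
$\bigoplus_n\Hom(P,i^!N[n])$ is finite-dimensional. The category
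$\thick(P)\cong D^b(Y)$ is saturated, so Lemma~\ref{lemma-crit}, applied to
$\End_\Lambda(P)$, shows that $i^!N\in\thick(P)$. In other words, $i^!N$ has bounded
coherent cohomology.

The modules $H^n(N)$ are cartesian by Lemma~\ref{lemma-proper}(a). So (\ref{eq-ses}) is
an exact sequence of quasi-coherent sheaves with a coherent middle term. It follows that
$H^n(N)[s]$ and $H^n(N)/sH^n(N)$ are coherent for all $n$ and vanish for all but
finitely many $n$. A cartesian module on which $s$ is injective is zero, so $N$ has
bounded cohomology. By Lemmas \ref{lemma-bounded} and \ref{lemma-proper}(a), each
$H^n(N)$ lies in $\thick(K)$. Therefore so does $N$.

\vspace{0.06in}

{\it Case of left modules.} Let $M$ be a left dg module with finite-dimensional
cohomology. By the previous case, the right module $M^*$ lies in $\thick(A)$. Hence
$M\cong M^{**}$ lies in $\thick(A^*)$. By Lemma~\ref{lemma-proper}(c), this is the
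category of perfect left modules.


\heading{Thickened points}
It remains to see that $\Perf(A)\cong\thick(K)$ has no strong generator. Consider the
point $y=(p_1,p_1)$ of $Y$. It lies in the chart $U_\alpha=U_0\times U_0$ and in none of
the other eight. Let $\mf{m}\subset\cO(U_\alpha)$ be its maximal ideal. The ring
$R_\alpha$ is $\cO(U_\alpha)[[s]]$ with the product
$$ a*b=\sum_{l\ge 0}\frac{s^l}{l!}\,\xi_1^l(a)\,\xi_2^l(b). $$
For $n\ge 1$ put
$$ I_n=\Big\{\ \sum_{j\ge 0} b_js^j\in R_\alpha \ : \
b_j\in\mf{m}^{n-j} \mbox{ for } j<n\ \Big\}. $$
Each application of $\xi_2$ lowers the order of vanishing at $y$ by at most one, and in
the product formula it comes with a factor of $s$. Hence $I_n$ is a left ideal.

Since $R$ is triangular with respect to the order on cells, the map
$r\mapsto e_\alpha re_\alpha$ is a ring homomorphism $R\to R_\alpha$. It makes
$N_n=R_\alpha/I_n$ into an $R$-module. We have $s^nN_n=0$ and
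$$ s^jN_n/s^{j+1}N_n\ \cong\ \cO(U_\alpha)/\mf{m}^{n-j}, \quad\quad 0\le j<n. $$
Because $y$ lies in only one chart, the right side is $\Gamma$ of the structure sheaf
of an infinitesimal neighborhood of $y$. So $N_n\in\thick(K)$, by
Lemma~\ref{lemma-proper}(a). But $s^{n-1}N_n\neq 0$, and $n$ is arbitrary. By
Lemma~\ref{lemma-odd}(c), there is no strong generator. This completes the proof of
Theorem~\ref{thm-main}. $\square$

\vspace{0.06in}

We record three consequences.

\vspace{0.06in}

1) Saturatedness is not preserved by tensor products. The categories $\Perf(A)$ and
$\Perf(A^{op})$ are saturated. The diagonal bimodule has finite-dimensional cohomology
and is not perfect, so $\Perf(A^{op}\otimes A)$ is not saturated.

\vspace{0.06in}

2) There is no fully faithful exact functor from $\Perf(A)$ to an Ext-finite
triangulated category with a strong generator. Such a functor would have a right
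adjoint, since $\Perf(A)$ is saturated. The adjoint would be exact and essentially
surjective, so it would take a strong generator to a strong generator.
Efimov~\cite{Ef} found the first proper dg algebra with no dg embedding into a smooth
and proper dg category, also by a trace argument. For $A$, embeddings are excluded
already at the triangulated level.

\vspace{0.06in}

3) Dg modules with finite-dimensional cohomology over a proper dg algebra need not form
a smooth, or even a strongly generated, category. For an ordinary finite-dimensional
algebra over a perfect field this category is smooth, by a theorem of Elagin, Lunts and
Schn\"urer~\cite{ELS}.


\heading{Perspectives}
One can picture $\Perf(A)$ as the category of complexes supported on the central fiber
of a formal family of noncommutative tori. The general fiber carries no coherent
sheaves, so it is invisible to functors of finite type, but the modules $N_n$ still
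detect it. General fibers with few objects were studied for K3 surfaces by Huybrechts,
Macr\`\i\ and Stellari~\cite{HMS}. Poisson and gerbe deformations of tori were studied
by Ben-Bassat, Block and Pantev~\cite{BBP}.

We have not decided whether the first implication in (\ref{eq-impl}) can be reversed
over a perfect field. To separate these two conditions by the present method one would
need a deformation in which a fixed power of $s$ kills all torsion objects. The
thickened points show that this fails in our example.

Characteristic zero was used in the product (\ref{eq-star}) and in the trace
computation. An example in characteristic $p$ would have to deal with sheaves whose
Chern character is divisible by $p$, presumably through obstructions of higher order.


\vspace{0.3in}

\noindent
{\bf References}

\vspace{-0.35in}

\def\refname{}

\end{document}
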